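# A SUPERPOLYNOMIAL LOWER BOUND FOR LARGE-SCALE GRADIENT METHODS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no gradient method with subquadratic memory can minimize smooth strongly convex functions with a number of oracle calls polynomial in the dimension $n$ and the logarithm of the condition number $\kappa$. For $\kappa=n^D$, a randomized method that stores $n^{2-\delta}$ bits needs $n^{\Omega(\delta\log D)}$ calls just to halve the initial objective gap. Gradients are exact, query points may have polynomially many bits, and function values may be supplied with inverse polynomial relative accuracy. Earlier memory bounds for convex minimization were at most quadratic in $n$ and required a nonsmooth objective.

## 1. Introduction.

Large-scale convex problems are solved by methods that keep only a few vectors in memory. Examples are the Fast Gradient Method [12], FISTA [2], and the Accelerated Composite Gradient Method (ACGM) of Florea and Vorobyov [8]. On a strongly convex problem with condition number $\kappa$, ACGM reaches accuracy $\epsilon$ in $\mathcal O(\sqrt\kappa\log(1/\epsilon))$ iterations, which is optimal in sufficiently high dimension [11]. However, this optimality ends once $\sqrt\kappa$ is much larger than the dimension $n$. Cutting plane methods then need only $\mathcal O(n\log(\kappa/\epsilon))$ gradients, but they store about $n^2$ numbers.

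Woodworth and Srebro [13] asked whether the advantages of the two families can be combined. Their Question 2 is whether nearly linear memory allows a polynomial number of oracle calls at superpolynomial accuracy. Marsden, Sharan, Sidford, and Valiant [9] showed that linear memory rules out the *optimal* number of calls, and their result was strengthened in [4, 7]. The best bounds known to us are due to Menart, Nikolov, and Shamir [10]. With $M$ bits, they are $\tilde\Omega(n^2/\sqrt M)$ for randomized methods and $\tilde\Omega(\min\{n^{1.6},n^{8/3}/M^{2/3}\})$ for deterministic ones. These bounds leave room for a linear memory method with about $n^2$ calls, and their objectives are nonsmooth. On the algorithmic side, recursive cutting plane methods [5] use $n^{2-\delta}$ memory, but their number of calls is exponential in a power of $n$.

Much stronger bounds hold for the feasibility problem, for which Blanchard [3] showed that linear memory forces a polynomial dependence on $1/\epsilon$ (see also [14]). However, the separation oracle of [3] changes from one iteration to the next, and its answers are not gradients of a convex function.

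In this work, we prove a superpolynomial lower bound for convex minimization itself (Theorem 7 and Corollary 8). It holds for smooth strongly convex objectives, for randomized methods, and for any memory size $n^{2-\delta}$. It answers Question 2 of [13] in the negative for methods that query points of polynomial bit length and receive exact gradients and approximate values. We do not settle the version with exact real values and queries of unlimited precision.

The hard objective is close to a quadratic with several widely separated levels of curvature. We add a small Lipschitz random field to its gradient. The field hides each level except along directions that nearly lie in the kernel of the preceding level. A method with small memory has to recompute such directions repeatedly, so the costs of the levels multiply. The perturbed field is not a gradient, but it agrees with the gradient of a smooth convex function outside a set that the method does not find.

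Charging a method for robustly independent near-kernel vectors is the idea of [9], and doing so recursively over levels is the idea of [3]. We also use a property of Wishart matrices from [6] and a construction in the spirit of Alberti's Lusin-type theorem for gradients [1].

**1.1. Assumptions and notation.** The composite problem of [8] is to minimize $f+\Psi$ over $\mathbb R^n$. For a lower bound it suffices to take $\Psi=0$. We denote by $\mathcal F(\kappa)$ the class of infinitely differentiable functions satisfying
$$\tfrac12 I\preceq\nabla^2f(x)\preceq\tfrac\kappa2 I,\qquad x\in\mathbb R^n,$$
and by $f^*$ the minimum of $f$. The symbol $\|\cdot\|$ stands for the Euclidean or operator norm, and $\Pi_V$ is the orthogonal projection onto a subspace $V$.

Query points belong to the grid
$$\mathcal G\overset{\text{def}}{=}2^{-B}\mathbb Z^n\cap[-2^B,2^B]^n,$$
where $B\ge1$ is an integer. The oracle returns the exact gradient $\nabla f(x)$ and a value $\tilde f(x)$. Here $\tilde f$ is a fixed function with
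$$|\tilde f(x)-f(x)|\le\tau\,(f(x)-f^*),\qquad x\in\mathcal G,\tag{1}$$
for some $0<\tau\le1$. For methods that ignore values, we can take $\tau=1$.

A deterministic *$M$-bit method* has states $s_t\in\{0,1\}^M$, with $s_0$ fixed. It is given by arbitrary measurable maps
$$x_t=\phi_t(s_t)\in\mathcal G,\qquad s_{t+1}=\psi_t\big(s_t,\tilde f(x_t),\nabla f(x_t)\big),\qquad t\ge0 .$$
Its output after $T$ calls is $x_T$. As in [9, 13], the computation between calls is unrestricted. A randomized method is a distribution over deterministic ones, so its random bits are not charged to memory.

Throughout, we fix $\delta\in(0,1]$ and integers $M,P,\Lambda$ with
$$M\le n^{2-\delta},\qquad 1\le P\le n^{\delta/8},\qquad \Lambda\ge\max\{n^P,\,B,\,1/\tau\}.\tag{2}$$
We assume that $n\ge n_0(\delta)$. In particular, $\Lambda$ exceeds any absolute constant we need. Absolute constants are denoted by $C$.

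## 2. Preliminaries.

We collect three tools that do not involve the memory constraint.

**2.1. Wishart matrices.** Let $\mathbb P_d$ be the law of $W=G^TG$, where $G$ is a $d\times m$ standard Gaussian matrix. Matrix-vector products reveal little about a small kernel of $W$.

**Lemma 1.** *Let $1\le q,r\le m/4$. Suppose that a randomized algorithm adaptively requests at most $q$ products $Wv$. Then every event $E$ determined by its random choices and the answers satisfies*
$$\mathbb P_m(E)\le e^{r^2}\,\mathbb P_{m-r}(E)^{1/2}.$$

*Proof.* See Appendix A. ∎

**2.2. A multiscale random field.** On $\mathbb R^{2n}$, let $\varphi(u)=c\,(1-\|u\|^2)_+^4$, with $c>0$ chosen so that $\int\varphi^2=1$. The kernel $K=\varphi*\varphi$ is radial and positive semidefinite. It satisfies $K(0)=1$ and vanishes for $\|u\|\ge2$.

Let $\omega$ be the volume of the unit ball. The mean of $1-\|u\|^2$ over this ball is $1/(n+1)$. Jensen's inequality therefore gives $1\le c^2\omega\le(n+1)^8$ and $\int\varphi\ge c\,\omega\,(n+1)^{-4}$. Directional derivatives of $\varphi$ of order at most three are bounded by $Cc$. With the Cauchy–Schwarz inequality, we obtain
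$$\|\nabla^iK\|\le\Lambda^5\quad(0\le i\le3),\qquad \frac1\omega\Big(\int\varphi\Big)^2\ge\Lambda^{-9}.\tag{3}$$

We call the numbers $s=2^j$, with integer $|j|\le3\Lambda$, the *scales*. There are at most $7\Lambda$ of them. Let $\zeta:\mathbb R^{2n}\to\mathbb R^n$ have independent centered Gaussian coordinates, each with covariance
$$\mathbb E\,\zeta_1(u)\zeta_1(u')=\sum_s s^2K\Big(\frac{u-u'}s\Big).$$
Since $\nabla K(0)=0$, it follows from (3) that
$$\operatorname{Var}\big(\zeta_1(u)-\zeta_1(u')\big)\le\Lambda^7\|u-u'\|^2.\tag{4}$$

We call a finite set *admissible* if the distances between its distinct points lie in $[2^{-\Lambda},2^{2\Lambda}]$. The next lemma controls the law of $\zeta$ on such a set, however its points are clustered.

**Lemma 2.** *Let $\{u_0,\dots,u_t\}\subset\mathbb R^{2n}$ be admissible, with $t<\Lambda$. Suppose that $u_0',\dots,u_t'$ satisfy*
$$\|(u_i'-u_j')-(u_i-u_j)\|\le\eta\|u_i-u_j\|\quad\text{for all }i,j,$$
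*where $\eta\le1/10$. Let $e=(i,j)$ range over the edges of a minimum spanning tree of the $u_i$, and put $\ell_e=\|u_i-u_j\|$. Let $\Sigma$ and $\Sigma'$ be the covariance matrices of the vectors*
$$\big((\zeta_1(u_i)-\zeta_1(u_j))/\ell_e\big)_e\qquad\text{and}\qquad\big((\zeta_1(u_i')-\zeta_1(u_j'))/\ell_e\big)_e .$$
*Then $\Sigma\succeq\Lambda^{-12}I$ and $\|\Sigma'-\Sigma\|\le\Lambda^8\eta$.*

*Proof.* See Appendix B. ∎

**2.3. Lipschitz fields as gradients.** A general vector field is not a gradient. However, the obstruction can be confined to thin random layers.

**Lemma 3.** *Let $U\subset\mathbb R^n$ be an admissible set containing $0$. Let $w:U\to\mathbb R^n$ be $\beta$-Lipschitz with $w(0)=0$. Then there is a random infinitely differentiable function $\xi:\mathbb R^n\to\mathbb R$ with $\xi(0)=0$ and $\|\nabla^2\xi\|\le\beta\Lambda^{12}$ everywhere, such that*
$$\mathbb P\big(\nabla\xi(u)\ne w(u)\big)\le14\Lambda^{-2},\qquad u\in U.$$

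*Proof.* Take the nested partitions of $\mathbb R^n$ into dyadic cubes whose sides are the scales. Translate all of them by one uniformly random vector in $[0,2^{3\Lambda})^n$.

In each cube $Q$ that meets $U$, choose a point $c_Q\in U\cap Q$. Put $d_Q=w(c_Q)-w(c_{Q'})$, where $Q'$ is the parent of $Q$. For the largest cubes, put $d_Q=w(c_Q)$. In both cases, a cube of side $s$ has $\|d_Q\|\le2\beta\sqrt n\,s$.

The *core* of $Q$ consists of its points at distance greater than $\Lambda^{-4}s$ from its boundary. A product of one-dimensional cutoffs gives a smooth function $\chi_Q$ that is supported inside $Q$, equals $1$ on the core, and satisfies
$$\|\nabla\chi_Q\|\le C\sqrt n\,\Lambda^4/s,\qquad\|\nabla^2\chi_Q\|\le Cn\Lambda^8/s^2 .$$
We define
$$\xi(u)=\sum_Q\chi_Q(u)\,\langle d_Q,u-c_Q\rangle+\text{const},$$
with the constant chosen so that $\xi(0)=0$. The Hessian of each term has norm at most $C\beta n^2\Lambda^8$. At any point, at most one term per scale contributes. This proves the Hessian bound.

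A point $u\in U$ lies in a core at every scale, except with probability at most $7\Lambda\cdot2n\Lambda^{-4}\le14\Lambda^{-2}$. If it does, then $\nabla\xi(u)=\sum_{Q\ni u}d_Q$. This sum telescopes to $w(c_Q)$, where $Q$ is the smallest cube containing $u$. That cube has diameter less than $2^{-\Lambda}$, so $c_Q=u$. ∎

## 3. The lower bound.

We first analyze a deterministic method against an *ideal oracle*, whose vector answers are not gradients. We pass to a convex objective and to randomized methods in subsection 3.5.

**3.1. The ideal oracle.** For $1\le p\le P+1$, we set
$$h_p=\Lambda^{100(4^{P+1-p}-1)},\qquad \rho_p=\frac{\Lambda^{-64}}{h_p}.\tag{5}$$
Thus $h_{P+1}=1$ and $h_p=\Lambda^{300}h_{p+1}^4$. We also set $\theta=\Lambda^{-20}$ and $m=\lfloor n/(4P)\rfloor$.

For each *level* $p=1,\dots,P$, draw independent standard Gaussian matrices $X_p\in\mathbb R^{m\times n}$ and $G_p\in\mathbb R^{m\times m}$. Define
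$$A_p=X_p^TG_p^TG_pX_p,\qquad H=I+\sum_{p=1}^Ph_pA_p,\qquad\|x\|_{(p)}^2=\|x\|^2+\sum_{j=1}^ph_j\,x^TA_jx .$$
We write $\|x\|_H=\|x\|_{(P)}$. This norm equals $\|Rx\|$, where
$$Rx=\big(x,\ \sqrt{h_1}\,G_1X_1x,\ \dots,\ \sqrt{h_P}\,G_PX_Px,\ 0\big)\in\mathbb R^{2n}.$$

Let $b$ be a fixed unit vector. Let $\nu(x)$, $x\in\mathcal G$, be independent standard Gaussian variables. The matrices, $\zeta$, and $\nu$ are mutually independent. At $x\in\mathcal G$, the ideal oracle returns
$$y(x)=\big(\tfrac12+\theta\nu(x)\big)\|Rx\|^2-\langle b,x\rangle,\qquad g(x)=Hx-b+\theta\big(\zeta(Rx)-\zeta(0)\big)\tag{6}$$
in place of the value and the gradient.

Let $\mathcal N=\bigcap_p\ker X_p$. We denote by $\mathcal R$ the event that the matrices satisfy
$$\|X_p\|\le n,\quad\|G_p\|\le n,\quad\sigma_{\min}(G_p)\ge n^{-3}\quad(1\le p\le P),\qquad\|\Pi_{\mathcal N}b\|^2\ge\tfrac12,\tag{7}$$
and that the noise satisfies
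$$\|\zeta(Rx)-\zeta(Rx')\|\le\Lambda^6\|x-x'\|_H,\qquad|\nu(x)|\le\Lambda^2,\qquad x,x'\in\mathcal G.\tag{8}$$

This event has probability $1-o(1)$ as $n\to\infty$, for the following reasons.

1. The two norm bounds follow from concentration of the Frobenius norm.
2. If $\sigma_{\min}(G_p)<n^{-3}$, then some row of $G_p$ is within $\sqrt m\,n^{-3}$ of the span of the other rows. Over all levels, this has probability at most $Pm^{3/2}n^{-3}$.
3. The subspace $\mathcal N$ is uniformly random and has codimension at most $n/4$.
4. We have $|\mathcal G|\le e^{3\Lambda^2}$, while a Gaussian deviates by more than $\Lambda^2$ standard deviations with probability at most $2e^{-\Lambda^4/2}$. Hence (8) follows from (4) and a union bound.

Under (7), we have
$$\|H\|\le1+Ph_1n^4\le\tfrac14\Lambda^{100\cdot4^P}.\tag{9}$$
Since $B\le\Lambda$ and $4^P\le\sqrt\Lambda$, the sets $R\mathcal G$ and $H^{1/2}\mathcal G$ are then admissible.

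**3.2. Hiding a level.** Fix a level $p$ and a subspace $V\subseteq\mathbb R^n$. The *$V$-restricted oracle* is obtained from (6) by two changes. In the term $Hx$, we replace $A_p$ by $A_p\Pi_V$. In $R$, we replace $X_p$ by $X_p\Pi_V$ and call the resulting map $R'$.

Because $K$ is radial, the Gaussian law of the restricted answers depends on level $p$ only through $A_p\Pi_V$. Both oracles give the deterministic answer $(0,-b)$ at $x=0$. By a *difference* of a set $S$ we mean a vector $x-x'$ with $x,x'\in S$.

**Lemma 4.** *Fix matrices satisfying (7), and distinct points $S=\{0,x_1,\dots,x_t\}\subset\mathcal G$ with $t<\Lambda$. Suppose that every difference $z$ of $S$ satisfies*
$$\operatorname{dist}(z,V)\le\rho_p\|z\|_H.\tag{10}$$
*Then the answers at $x_1,\dots,x_t$ have a density $\pi$ under the ideal oracle and a density $\pi^V$ under the restricted oracle. At every list of answers that the ideal oracle can produce under (8),*
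$$|\log(\pi/\pi^V)|\le\Lambda^{-2}.$$

*Proof.* Put $\eta=\Lambda^{-60}$. By (5), (7), and (10), every difference $z$ satisfies
$$\|h_pA_p(I-\Pi_V)z\|\le\eta\|z\|_H,\qquad\|(R-R')z\|\le\eta\|Rz\|.\tag{11}$$

Take a minimum spanning tree of $RS$. We replace the answers by the quantities
$$\frac{g(x)-g(x')-H(x-x')}{\theta\|x-x'\|_H}\qquad\text{and}\qquad\frac{y(x_i)-\frac12\|x_i\|_H^2+\langle b,x_i\rangle}{\theta\|x_i\|_H^2},$$
where $(x,x')$ runs over the tree edges and $1\le i\le t$. This is an invertible affine change of variables, and we use the same one for both oracles.

Under the ideal oracle, the new variables are centered. Their covariance is block diagonal, with one identity block and $n$ copies of the matrix $\Sigma$ from Lemma 2.

Under the restricted oracle, $\Sigma$ is replaced by $\Sigma'$. By (11), the diagonal entries of the identity block change by at most $5\eta$, and each displayed quantity has a mean of norm at most $2\eta/\theta$.

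Now multiply by the inverse square root of the ideal covariance. By Lemma 2, the two laws become $N(0,I)$ and $N(\mu,I+\Delta)$, with $\|\mu\|,\|\Delta\|\le\Lambda^{-32}$. The dimension is at most $2\Lambda^2$. Under (8), the transformed answer vector $v$ has norm at most $\Lambda^{13}$. The formula for the Gaussian density gives
$$|\log(\pi/\pi^V)|\le C\Lambda^{-32}\big(2\Lambda^2+\|v\|^2\big)\le\Lambda^{-2}.\qquad∎$$

**3.3. Runs and chains.** We set
$$k=\lceil n^{1-\delta/2}\rceil,\qquad\lambda=\lceil n^{\delta/6}\rceil,\qquad q=4\lambda^2k.$$
By (2), for $n\ge n_0(\delta)$ these numbers satisfy
$$M\le k^2,\qquad3\le k\le q\le m/4,\qquad2\lambda^P+1\le\Lambda.\tag{12}$$

Fix a deterministic $M$-bit method. A *run* of length $\ell$ is specified by a starting time $t\le\lambda^P-\ell$ and a state in $\{0,1\}^M$. It consists of the $\ell$ points that the method queries from that time and state when it interacts with the ideal oracle. The state need not be reachable. There are at most $2^M\Lambda$ specifications for each length.

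The *query set* of two runs is the set of their points together with $0$. We work with pairs of runs because a difference involves two points.

For $1\le p\le P+1$, a *$p$-chain* in a set $S$ is a sequence $z_1,\dots,z_r$ of differences of $S$ such that
$$\operatorname{dist}\big(z_i,\operatorname{span}(z_1,\dots,z_{i-1})\big)>\rho_p\|z_i\|_{(p-1)},\qquad1\le i\le r.\tag{13}$$
Every subsequence of a $p$-chain is a $p$-chain. The definition involves only the levels before $p$.

The next lemma shows that a short chain at one level requires a long chain at the preceding level.

**Lemma 5.** *Let $1\le p\le P$ and $1\le r\le k$. Fix the specifications of two runs, and let $S$ be their query set. Let $E$ be the event that $\mathcal R$ holds, that $S$ has no $p$-chain of length $q$, and that $S$ has a $(p+1)$-chain of length $r$. Then*
$$\mathbb P(E)\le\Lambda^{-8r^2}.$$

*Proof.* Execute the two runs one after the other. Let $x_1,x_2,\dots$ be the distinct nonzero queries in order of appearance. A repeated query receives its earlier answer.

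We maintain a $p$-chain greedily, with a fixed rule for ties. When $x_t$ has been chosen but not yet answered, we append differences of $\{0,x_1,\dots,x_t\}$ for as long as (13) permits. We abort if the chain reaches length $q$. Otherwise, let $V_t$ be its span. Then (10) holds with $V=V_t$ for every difference of $\{0,x_1,\dots,x_t\}$. Both $x_t$ and $V_t$ are determined by the earlier answers and the levels before $p$.

Put
$$\alpha=\frac{\Lambda^3}{\rho_{p+1}\sqrt{h_p}},\qquad\text{so that}\qquad\frac{\alpha}{\rho_{p+1}}\overset{(5)}{=}\Lambda^{-19}.$$
Let $E'$ be the event that we do not abort and that there are normalized differences $z_1,\dots,z_r$ of $S$ with
$$\|z_i\|=1,\qquad\operatorname{dist}\big(z_i,\operatorname{span}(z_1,\dots,z_{i-1})\big)\ge\rho_{p+1},\qquad\|X_pz_i\|\le\alpha.\tag{14}$$
Under (7), a unit vector $z$ satisfies $\|z\|_{(p)}\ge\max\{1,\sqrt{h_p}\,\Lambda^{-3}\|X_pz\|\}$. Together with (13), this shows that $E\subseteq E'\cap\mathcal R$. We bound the probability of the latter event in three steps.

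*Step 1: simulation.* Let $\mathbb Q_m$ be the law of the following experiment. The matrices are drawn as before. The answer at $x_t$ is drawn from the law of the $V_t$-restricted oracle, conditioned on the answers already given.

Fix matrices satisfying (7). Write $\pi_t$ and $\pi_t^V$ for the densities of Lemma 4 at the first $t$ queries, with $\pi_0=\pi_0^V=1$. On a transcript that does not abort, the ratio of the ideal density to the simulated density is
$$\prod_t\frac{\pi_t/\pi_{t-1}}{\pi_t^{V_t}/\pi_{t-1}^{V_t}}.$$
Lemma 4 applies with $V=V_t$ both to the first $t$ queries and to the first $t-1$ queries. On transcripts compatible with (8), the ratio is therefore at most $e^{2/\Lambda}\le2$. Integrating over transcripts and then over matrices, we get
$$\mathbb P(E)\le2\,\mathbb Q_m(E').\tag{15}$$

*Step 2: enlarging the kernel.* The simulation uses level $p$ only through $A_p\Pi_{V_t}$. It thus needs only the products $X_p^TWX_pz$, where $W=G_p^TG_p$ and $z$ ranges over the greedy chain. It is well defined for every positive semidefinite $W$.

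Condition on $X_p$ and on the other levels. The simulation is then a randomized algorithm that requests fewer than $q$ products with $W$, and $E'$ is determined by its transcript. Let $\mathbb Q_{m-r}$ be the law of the same experiment when $G_p$ has $m-r$ rows. Lemma 1 and Jensen's inequality give
$$\mathbb Q_m(E')\le e^{r^2}\,\mathbb Q_{m-r}(E')^{1/2}.\tag{16}$$

*Step 3: the unseen rows.* Under $\mathbb Q_{m-r}$, condition on $G_p$. Let the columns of $Z\in\mathbb R^{m\times r}$ be an orthonormal basis of its kernel. Then $Y=Z^TX_p$ is an $r\times n$ standard Gaussian matrix independent of $G_pX_p$. The simulation depends on level $p$ only through $A_p$, so $Y$ is independent of $S$.

Given $S$, there are at most $\Lambda^{2r}$ sequences of $r$ normalized differences. Fix one that satisfies the distance condition in (14). Conditionally on $Yz_1,\dots,Yz_{i-1}$, the $r$ coordinates of $Yz_i$ are independent Gaussians with standard deviation at least $\rho_{p+1}$. The last condition in (14) forces each of them into $[-\alpha,\alpha]$. Hence
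$$\mathbb Q_{m-r}(E')\le\Lambda^{2r}(\alpha/\rho_{p+1})^{r^2}\le\Lambda^{-17r^2}.\tag{17}$$

Combining (15), (16), and (17) yields $\mathbb P(E)\le2e^{r^2}\Lambda^{-17r^2/2}\le\Lambda^{-8r^2}$. ∎

**3.4. Recursion over the levels.** For $r=k$, the probability in Lemma 5 is small enough for a union bound over all memory states. This is the only place where the memory constraint is used.

**Proposition 6.** *With probability $1-o(1)$, the event $\mathcal R$ holds and every point $x$ of the run of length $\lambda^P$ that starts from $s_0$ at time $0$ satisfies*
$$\|x\|\le\Lambda^{-64}\|x\|_H.\tag{18}$$

*Proof.* For $1\le p\le P$, let $\mathcal S_p$ be the event that no two runs of length $\lambda^{p-1}$ have a $p$-chain of length $k$ in their query set. The event $\mathcal S_1$ always holds, because two points span at most two dimensions and $k\ge3$.

We claim that, under $\mathcal S_p$, no two runs of length $\lambda^p$ have a $p$-chain of length $q$. Cut the two runs into $2\lambda$ pieces of length $\lambda^{p-1}$. Each piece is itself a run, specified by the time and state at which it begins. Each vector of a chain is a difference of the query set of some pair of pieces, and there are at most $4\lambda^2$ such pairs. A chain of length $q=4\lambda^2k$ would thus have a subsequence of length $k$ belonging to one pair. This contradicts $\mathcal S_p$ and proves the claim.

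For $p<P$, we apply Lemma 5 with $r=k$ to every pair of specifications of length $\lambda^p$. By the claim and (12),
$$\mathbb P\big((\mathcal R\cap\mathcal S_p)\setminus\mathcal S_{p+1}\big)\le(2^M\Lambda)^2\Lambda^{-8k^2}\le\Lambda^{-2}.$$
It follows that $\mathcal R\cap\mathcal S_P$ has probability $1-o(1)$.

Finally, we apply Lemma 5 with $p=P$ and $r=1$ to two copies of the run that starts from $s_0$. With probability $1-o(1)$, its query set has no $(P+1)$-chain of length one. Since $\rho_{P+1}=\Lambda^{-64}$, this gives (18) for each difference $x-0$. ∎

**3.5. Complexity analysis.** It remains to replace the ideal oracle by the oracle of a convex function.

**Theorem 7.** *Let $\delta\in(0,1]$ and $n\ge n_0(\delta)$, let $M,P,\Lambda$ satisfy (2), and let*
$$\kappa\ge\Lambda^{100\cdot4^P}.$$
*Consider any randomized $M$-bit method that makes $T<n^{\delta P/6}$ oracle calls. Then there exist $f\in\mathcal F(\kappa)$ and $\tilde f$ satisfying (1) such that, with probability at least $0.9$,*
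$$f(x_T)-f^*>\tfrac12\big(f(0)-f^*\big).$$
*Moreover, $\|\nabla f(0)\|=1$ and $f(0)-f^*\ge1/5$, and there is a constant matrix $H$ with*
$$(1-\Lambda^{-2})H\preceq\nabla^2f(x)\preceq(1+\Lambda^{-2})H,\qquad x\in\mathbb R^n.\tag{19}$$

*Proof.* Draw the ideal oracle and suppose that $\mathcal R$ holds. On $U=H^{1/2}\mathcal G$, define
$$w(H^{1/2}x)=\theta H^{-1/2}\big(\zeta(Rx)-\zeta(0)\big).$$
Since $H\succeq I$, (8) shows that $w$ is $\Lambda^{-14}$-Lipschitz. Draw $\xi$ from Lemma 3, using a translation independent of everything else, and set
$$f(x)=\tfrac12x^THx-\langle b,x\rangle+\xi(H^{1/2}x).$$
Then $f(0)=0$ and (19) holds. With (9), this gives $f\in\mathcal F(\kappa)$. Let $\tilde f(x)=y(x)$ wherever this choice satisfies (1), and let $\tilde f(x)=f(x)$ elsewhere. The distribution of $(f,\tilde f)$ does not depend on the method.

Fix a deterministic method. Let $x_0,\dots,x_T$ be its points under the ideal oracle, and note that $T+1\le\lambda^P$. These points are independent of the translation. By Lemma 3 and Proposition 6, with probability $1-o(1)$ every $x\in\{0,x_0,\dots,x_T\}$ satisfies both (18) and
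$$\nabla f(x)=g(x).\tag{20}$$
We work on this event.

At $x=0$, (20) gives $\nabla f(0)=-b$. Hence (19) implies
$$\big|f(x)-\tfrac12\|x\|_H^2+\langle b,x\rangle\big|\le\tfrac12\Lambda^{-2}\|x\|_H^2,\qquad x\in\mathbb R^n.\tag{21}$$
The point $x=\Pi_{\mathcal N}b$ satisfies $\|x\|_H^2=\langle b,x\rangle\ge1/2$, so $f^*\le-1/5$. On the other hand, (18) and (21) give
$$f(x_t)\ge\tfrac25\|x_t\|_H^2-\Lambda^{-64}\|x_t\|_H\ge\tfrac15\|x_t\|_H^2-\Lambda^{-1},\qquad0\le t\le T.\tag{22}$$
In particular, $f(x_t)-f^*\ge\|x_t\|_H^2/5$. From (6), (8), and (21), we obtain
$$|y(x_t)-f(x_t)|\le\Lambda^{-2}\|x_t\|_H^2\le\tau\,(f(x_t)-f^*).$$
Thus $\tilde f(x_t)=y(x_t)$. Together with (20), this shows by induction on $t$ that the method visits the same points under the oracle $(\tilde f,\nabla f)$. Its output satisfies
$$f(x_T)-f^*\overset{(22)}{\ge}-\Lambda^{-1}-f^*>\tfrac12\big(f(0)-f^*\big).$$

All the probability estimates are uniform over deterministic methods, so they also hold for a randomized method. By averaging, some realization of $(f,\tilde f)$ has the stated properties with probability at least $0.9$ over the method's random choices. ∎

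**Corollary 8.** *Fix $\delta\in(0,1]$ and let $n\to\infty$. Suppose that a randomized method stores at most $n^{2-\delta}$ bits and makes $T$ calls. Suppose also that it halves the gap $f(0)-f^*$ with probability at least $1/2$, for every $f\in\mathcal F(\kappa)$ and every $\tilde f$ satisfying (1).*

1. *If $B$ and $1/\tau$ are bounded by a polynomial in $n$, and $\kappa=n^D$ with $D\to\infty$ and $D\le n$, then*
$$T\ge n^{(\delta/12-o(1))\log_2D}.$$
2. *If $\log(nB/\tau)=o(\log\kappa)$, then $T$ grows faster than every polynomial in $n$.*

*Proof.* For the first claim, take $\Lambda=n^P$, where $P$ is the largest integer with $100P\,4^P\le D$. Then $P=(1/2-o(1))\log_2D$, and (2) holds for large $n$.

For the second claim, take any constant $P$ and $\Lambda=n^P\lceil B/\tau\rceil$. Then $\log\Lambda=o(\log\kappa)$, so Theorem 7 applies for large $n$. ∎

Taking $D=\log n$ in the first claim rules out every bound on $T$ that is polynomial in $n$ and $\log\kappa$.

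## 4. Discussion.

Theorem 7 makes no assumption on how a method forms its iterates. Within the model of subsection 1.1, it covers ACGM, nonlinear conjugate gradients, limited memory quasi-Newton schemes, and bundle methods, as long as their state fits in $n^{2-\delta}$ bits. Cutting plane methods need only $n^2$ bits up to logarithmic factors [13]. The memory threshold for polynomial complexity is therefore quadratic, up to a factor $n^{o(1)}$. By (19), this is already the case for objectives whose Hessian is nearly constant.

The result also transfers to the Lipschitz setting of [13]. For $f$ as in Theorem 7, the function $x\mapsto f(2x)/(4\kappa)$ is convex and $1$-Lipschitz on the unit ball, which contains its minimizer. The method fails to minimize it to accuracy $\epsilon=1/(40\kappa)$. Thus, for polynomially bounded $B$ and $1/\tau$, accuracy $n^{-D}$ requires $n^{\Omega(\delta\log D)}$ calls. Table 1 places this bound among the earlier ones.

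Table 1: Lower bounds for randomized methods with nearly linear memory

| Feature | [9] | [10] | [3] | This work |
|---|---|---|---|---|
| Convex minimization | yes | yes | no | yes |
| Smooth, strongly convex | no | no | no | yes |
| Function values | exact | exact | none | relative error $\tau$ |
| Query precision | unlimited | unlimited | unlimited | $\mathcal O(B)$ bits per entry |
| Number of calls | $\tilde\Omega(n^{4/3})$ | $\tilde\Omega(n^{3/2})$ | $\epsilon^{-2+o(1)}$ | $n^{\Omega(\log D)}$ |

Both precision assumptions are used in the proof. The bound on $B$ limits the number of scales in Lemmas 2 and 3. The error allowed by (1) conceals the values of $\xi$, which might otherwise lead a method to the thin layers where $\nabla f\ne g$. By Corollary 8, values with any $o(\log\kappa)$ correct leading bits are insufficient, but our argument does not cover exact values. Nor does it show that the factor $\sqrt\kappa$ of accelerated methods is necessary when $\sqrt\kappa\gg n$. It shows that, in this model, no method with subquadratic memory can replace that factor by a polynomial in $n$ and $\log\kappa$.

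**Appendix A. Proof of Lemma 1.**

We may assume that the algorithm makes exactly $q$ queries and that they are orthonormal. The following decomposition is the one used in [6].

Let $W$ have law $\mathbb P_d$, and choose an orthonormal basis that begins with the first query. Split the remaining columns of $G$ into components parallel and orthogonal to its first column. This gives
$$W=\begin{pmatrix}a&\sqrt a\,v^T\\ \sqrt a\,v&vv^T+W'\end{pmatrix}.$$
Here $a\sim\chi_d^2$, $v\sim N(0,I_{m-1})$, and $W'$ is a Wishart matrix of size $m-1$ with $d-1$ degrees of freedom. The three are independent. Each later query can be answered from $a$, $v$, and one product with $W'$.

By induction, the transcript is a function of independent variables $a_j\sim\chi^2_{d-j}$, $0\le j<q$, and of further independent randomness. Neither the function nor the law of the further randomness depends on $d$.

Let $p_i$ be the density of $\chi^2_i$. For $i=m-j$, we have $i-r\ge m/2$. Since $(\log\Gamma)''(x)\le2/x$ for $x\ge1$,
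$$\int\frac{p_i^2}{p_{i-r}}=\frac{\Gamma\big(\frac{i+r}2\big)\Gamma\big(\frac{i-r}2\big)}{\Gamma\big(\frac i2\big)^2}\le\exp\Big(\frac{2r^2}m\Big).$$
The likelihood ratio of $(a_0,\dots,a_{q-1})$ thus has second moment at most $e^{2qr^2/m}\le e^{r^2/2}$ under $\mathbb P_{m-r}$. The Cauchy–Schwarz inequality completes the proof. ∎

**Appendix B. Proof of Lemma 2.**

We start with the lower bound. Let $a=(a_e)$ be a unit vector, and choose an edge $e$ with $a_e^2\ge1/\Lambda$. Write the combination of normalized increments with coefficients $a$ as $\sum_i\mu_i\zeta_1(u_i)$.

Deleting $e$ splits the tree into two parts. Since the tree is minimal, these parts are at distance at least $\ell_e$ from each other. If $J$ is one of them, then $|\sum_{i\in J}\mu_i|=|a_e|/\ell_e$.

Choose a scale $s\in(\ell_e/4,\ell_e/2]$. Keeping only its contribution to the variance, we get
$$a^T\Sigma a\ge s^2\int\Big(\sum_i\mu_i\,\varphi(v-u_i/s)\Big)^2dv.$$
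The terms with $i\in J$ are supported on a set of volume at most $\Lambda\omega$, on which the other terms vanish. The Cauchy–Schwarz inequality on this set gives
$$a^T\Sigma a\ge\frac{s^2a_e^2}{\ell_e^2}\cdot\frac{(\int\varphi)^2}{\Lambda\omega}\overset{(3)}{\ge}\frac{\Lambda^{-11}}{16}\ge\Lambda^{-12}.$$

For the second bound, fix two edges $e,e'$ and a scale $s$, and put $F(u)=s^2K(u/s)$. By (3), $\|\nabla^iF\|\le\Lambda^5s^{2-i}$ for $0\le i\le3$. The contribution of $s$ to $\ell_e\ell_{e'}\Sigma_{ee'}$ is a mixed second difference of $F$ along the two edges.

Call an edge *short* if its length is at most $s$. Suppose that $i\in\{0,1,2\}$ of the two edges are short, and apply the fundamental theorem of calculus along each short edge. The mixed difference becomes a signed sum of at most four averages of terms
$$\nabla^iF(v)[\text{short edge vectors}].$$
Here $v$ is a difference of two of the points $u_j$, plus a combination of the short edge vectors with coefficients in $[-1,1]$.

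The same formula holds for the points $u_j'$, with a vector $v'$ in place of $v$. By hypothesis,
$$\|v'-v\|\le\eta\,(\|v\|+4s).$$
If $\|v\|>4s$, then $\|v'\|>2s$ and both terms vanish. Otherwise $\|v'-v\|\le8\eta s$, and each short edge vector changes by at most $\eta$ times its length. The term then changes by at most
$$11\,\eta\,\Lambda^5s^{2-i}\prod_{\text{short edges}}\ell\ \le\ 11\,\eta\,\Lambda^5\ell_e\ell_{e'},$$
where we used that the remaining edges are longer than $s$.

Summing over at most four averages and $7\Lambda$ scales gives $|\Sigma'_{ee'}-\Sigma_{ee'}|\le\Lambda^7\eta$. The matrices have fewer than $\Lambda$ rows, so $\|\Sigma'-\Sigma\|\le\Lambda^8\eta$. ∎
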